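\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{The number of directions in discretized projection theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of directions needed in the projection theorems of Bourgain and He at scale $\delta$ is of order $\log\log(1/\delta)$. The entropy inequality behind the upper bound also gives a discretized Marstrand--Mattila theorem with $(\log\log(1/\delta))^{O(1)}$ directions.
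\end{abstract}

\maketitle

A discretized projection theorem is an estimate
\begin{equation}\label{proj}
\max_{V\in\Theta}|\pi_VA|_\delta\ge\delta^{-\tau}.
\end{equation}
Here $1\le k<d$, the set $\Theta$ consists of $k$-dimensional subspaces of $\R^d$, which we call directions, $\pi_V$ is orthogonal projection onto $V$, and $|\cdot|_\delta$ is the $\delta$-covering number. The estimate should hold for every \emph{$(\delta,\sigma,\e)$-set} $A$, meaning a Borel subset of $[0,1)^d$ that carries a probability measure $\mu$ with
\begin{equation}\label{frost}
\mu(B(x,r))\le\delta^{-\e}r^\sigma\qquad\text{for all }x\in\R^d,\ r\ge\delta.
\end{equation}
If $\Theta$ consists of the coordinate $k$-planes, the Loomis--Whitney (or Shearer) inequality gives \eqref{proj} with $\tau=k\sigma/d-O(\e)$. If $\Theta$ is the whole Grassmannian, the discretized form of the theorem of Marstrand \cite{Mar} and Mattila \cite{Mat} gives the optimal exponent $\tau=\min(\sigma,k)-O(\e)$.

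Much smaller sets $\Theta$ also work. Bourgain \cite{Bo} for $k=1$, and He \cite{He} for general $k$, improved on the exponent $k\sigma/d$ for all $\Theta$ that satisfy a power-law non-concentration condition. Fiedler and Stull \cite{FS} asked how small a set of directions can be if it is to contain a good direction for every set, and constructed small ones for regular classes of sets. For Ahlfors regular sets of dimension one in the plane, Orponen \cite{Or1} had shown that boundedly many directions suffice in \eqref{proj}. Recently Cohen, Shmerkin, Wang, and Zakharov \cite{CSWZ}, building on Orponen and Shmerkin \cite{OS}, obtained the optimal exponent for arbitrary sets and for all ``spread-out'' $\Theta$. The theorems in \cite{Bo,He,CSWZ} use at least $\delta^{-\kappa}$ directions, where $\kappa>0$ is arbitrarily small but fixed.

We determine how many directions are really needed to improve on Loomis--Whitney. Let $N(\delta,\sigma,\e)$ be the least cardinality of a set $\Theta$ such that
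\[
\max_{V\in\Theta}|\pi_VA|_\delta\ge\delta^{-k\sigma/d-\e}\qquad\text{for every $(\delta,\sigma,\e)$-set }A,
\]
with $N=\infty$ if there is no such set. Throughout, $\delta=2^{-n}$ for an integer $n$, and logarithms are to base $2$. Thus $\log\log(1/\delta)=\log n$.

\begin{theorem}\label{main}
Let $1\le k<d$ and $0<\sigma<d$. There is $\e_0>0$ such that for each $0<\e\le\e_0$ there are constants $c,C>0$ with
\[
c\log\log(1/\delta)\le N(\delta,\sigma,\e)\le C\log\log(1/\delta)
\]
for all sufficiently small $\delta$. The lower bound holds for every $\e>0$.
\end{theorem}

In the plane, the upper bound is attained by the two axes together with the lines of slope $2^{\pm s}$, where $s$ runs over a random set of $O(\log n)$ integers between $1$ and $n$.

With slopes that have several nonzero binary digits, we reach the optimal exponent.

\begin{theorem}\label{marstrand}
Let $1\le k<d$ and $0<\e<1$. There is $L$ such that for all sufficiently small $\delta$ there is a nonempty set $\Theta$ of at most $(\log\log(1/\delta))^L$ directions with the following property. Let $0<\sigma\le d$, and let $\mu$ be a probability measure on $[0,1)^d$ satisfying \eqref{frost}. Then all but at most $\e|\Theta|$ of the directions $V\in\Theta$ satisfy
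\[
|\pi_VA|_\delta\ge\delta^{-\min(\sigma,k)+(k+4)\e}\qquad\text{for every Borel set $A$ with }\mu(A)\ge\e.
\]
\end{theorem}

By Theorem \ref{main}, the cardinality in Theorem \ref{marstrand} is optimal up to the value of $L$ when $\e$ is small. We do not know whether $C_\e\log\log(1/\delta)$ directions suffice there. The condition $\mu(A)\ge\e$ cannot be weakened to $\mu(A)\ge\delta^\e$ for so few directions, as one sees in the plane from a union of segments, one perpendicular to each $V\in\Theta$.

The lower bound uses progressions generated by monomials in the slopes. These are the standard examples for sums of transcendental dilates \cite{KL,CL}; our task is to make them satisfy \eqref{frost}. The upper bounds compare two directions at distance $2^{-s}$. That such a comparison forces a projection to be locally uniform is an idea from the work of Orponen \cite{Or2} and Wu \cite{Wu}, and Lemma \ref{local} below is a relative of Hochman's inverse theorem \cite{Ho}. The use of logarithmically many shifts follows the Cayley expanders of Alon and Roichman \cite{AR} and the dimension expanders of Dvir and Shpilka \cite{DS}. We average over translates of the dyadic grid, as in \cite{Va}. The proofs rely only on Hoeffding's inequality and on basic facts about entropy, for which see \cite{CT}.

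We prove the lower bound of Theorem \ref{main} in \S\ref{lower}. In \S\ref{upper} we state the main entropy inequality, Proposition \ref{tech}, deduce the upper bound from it, and then prove it. Theorem \ref{marstrand} is derived from the same proposition in \S\ref{mm}.

We write $m=d-k$. For a $k\times m$ matrix $T$, let $V_T$ be the row space of $(I\ \ T)$. If the entries of $T$ lie in $[-1,1]$, then $|\pi_{V_T}A|_\delta$ is comparable to the $\delta$-covering number of $\{u+Tw:(u,w)\in A\}$, with constants depending only on $d$. By choosing a largest minor, one sees that every direction has this form after a permutation of the coordinates.

\section{Lower bound for $N(\delta,\sigma,\e)$}\label{lower}

Given at most $c\log n$ directions, we build a product set whose projections in all of them are nearly as small as Loomis--Whitney allows. Constants in this section depend on $d,\sigma,\e$, and all $o(\cdot)$ terms are uniform in $\Theta$.

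\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Put $\alpha=\sigma/d$, and fix an integer $D$ so large that
\[
\alpha':=\alpha(1+m/D)<\min(1,\alpha+\e/k).
\]
Let $c=(20d^2\log(4D))^{-1}$ and $1\le|\Theta|\le c\log n$. Represent each $V\in\Theta$ by a matrix with entries in $[-1,1]$, and list all these entries, with repetitions, as $t_1,\dots,t_M$. For large $n$ we have $(4D)^{M+1}\le n^{0.1}$. Each row of each matrix corresponds to a set $J$ of $m$ indices.

We will find a finite set $F\subset[-\frac14,\frac14]$ and a probability measure $\nu$ on $F$ such that
\begin{equation}\label{goal}
\nu(I)\le2^{o(n)}|I|^\alpha,\qquad\Big|F+\sum_{i\in J}t_iF\Big|_\delta\le2^{\alpha'n+o(n)}
\end{equation}
for all intervals $I$ of length $|I|\ge\delta$ and all rows $J$. Then $A=(F+\frac12)^d$ is a $(\delta,\sigma,\e)$-set, and $|\pi_VA|_\delta\le2^{k\alpha'n+o(n)}<\delta^{-k\sigma/d-\e}$ for every $V\in\Theta$, as required.

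\smallskip
\emph{The progressions.} Moving each $t_i$ by at most $\delta$ does not affect \eqref{goal}. So we may assume that $t_i\in[-1,1]$ is an odd multiple of $2^{-e_i}$, where $e_i=(4D)^in$. For $\Lambda\subset\{0,\dots,D\}^M$ and an integer $K\le2^n$, let
\[
\Gamma(\Lambda,K)=\Big\{\sum_{\mathbf a\in\Lambda}c_{\mathbf a}t^{\mathbf a}:\ c_{\mathbf a}\in\Z,\ |c_{\mathbf a}|\le K\Big\}.
\]
The $2$-adic valuations of the monomials $t^{\mathbf a}$ are distinct multiples of $4Dn$. A nonzero integer of size at most $2^{n+1}$ has valuation between $0$ and $n+1$. Hence different coefficient vectors give different numbers, and $|\Gamma(\Lambda,K)|=(2K+1)^{|\Lambda|}$. Also, all elements are integer multiples of $2^{-D\sum e_i}$, so the nonzero ones have size at least $2^{-n^{1.1}}$.

Let $K_0=2^{\lceil n^{0.7}\rceil}$ and $\Lambda_0=\{0,\dots,D-1\}^M$. Let $\Lambda_J$ be the union of $\Lambda_0$ and its translates by the $i$th basis vectors, $i\in J$, so that $|\Lambda_J|\le(1+m/D)|\Lambda_0|$. Define
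\[
\Gamma_0=\Gamma(\Lambda_0,K_0),\qquad\Gamma_J=\Gamma(\Lambda_J,dK_0)\supset\Gamma_0+\sum_{i\in J}t_i\Gamma_0.
\]
Put $\ell=\alpha^{-1}\log|\Gamma_0|$, so that $n^{0.7}\le\ell=O(n^{0.8})$. From now on $\Gamma=\Gamma(\Lambda,K)$ denotes $\Gamma_0$ or one of the $\Gamma_J$, and $\alpha_\Gamma=\ell^{-1}\log|\Gamma|$. Then $\alpha_{\Gamma_0}=\alpha$ and $\alpha_{\Gamma_J}\le\alpha'+o(1)$.

Let $\cR$ be the set of integer multiples of $\ell$ in $[-2n^{1.1},2n]$, so that $|\cR|=O(n^{0.4})$. For $u\in\cR$, choose $\lambda_u$ independently and uniformly from $[2^{-u},2^{1-u}]$. Define
\[
\Sigma(\gamma)=\sum_{u\in\cR}\lambda_u\gamma_u,\qquad Z_\Gamma(v)=\#\{\gamma\in\Gamma^{\cR}:|\Sigma(\gamma)|\le2^{-v}\}.
\]

\smallskip
\emph{Estimating $Z_\Gamma$.} We claim that the $\lambda_u$ can be chosen so that
\begin{equation}\label{Z}
\log Z_\Gamma(v)=\log Z_\Gamma(0)-\alpha_\Gamma v+o(n)
\end{equation}
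for all $\Gamma$ and all integers $0\le v\le n$. Fix $\Gamma$, let $z(x)$ be the number of its elements of size at most $2^{-x}$, and put
\[
\zeta(v)=\sum_{u\in\cR}\log z(v-u)=\log\#\Big\{\gamma\in\Gamma^\cR:\max_u2^{-u}|\gamma_u|\le2^{-v}\Big\}.
\]
The function $\zeta$ is nonincreasing, and by telescoping
\[
\zeta(v)-\zeta(v+\ell)=\log z(v-\max\cR)-\log z(v+\ell-\min\cR)\le\log|\Gamma|=\alpha_\Gamma\ell.
\]
Equality holds for $|v|\le3n/2$, because the nonzero elements of $\Gamma$ have size between $2^{-n^{1.1}}$ and $2^{n/4}$. Therefore $\zeta(v)=\zeta(0)-\alpha_\Gamma v+O(\ell)$ for $|v|\le3n/2$, and
\[
\zeta(w)\le\zeta(v)+\alpha_\Gamma(v-w)+\log|\Gamma|\qquad\text{for all }w\le v.
\]
The triangle inequality gives $\log Z_\Gamma(v)\ge\zeta(v+\log(2|\cR|))$ for every choice of the $\lambda_u$. In the other direction, if $\max_u2^{-u}|\gamma_u|>2^{-w-1}$, then $|\Sigma(\gamma)|\le2^{-v}$ with probability at most $2^{2+w-v}$. Since $\alpha_\Gamma$ is bounded away from $1$, summing over integers $w$ gives
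\[
\E Z_\Gamma(v)\le2^{\zeta(v)}+\sum_{w<v}2^{2+w-v}2^{\zeta(w)}=O\big(|\Gamma|\,2^{\zeta(v)}\big).
\]
There are $O(n\log n)$ pairs $(\Gamma,v)$. By Markov's inequality, some choice of the $\lambda_u$ has $\log Z_\Gamma(v)\le\zeta(v)+o(n)$ for all of them. This proves \eqref{Z}.

\smallskip
\emph{The set $F$.} For any interval $I$ of length $2^{-v}$ we have
\begin{equation}\label{double}
\#\{\gamma\in(\Gamma+\Gamma)^\cR:\Sigma(\gamma)\in I\}\le4^{|\Lambda||\cR|}Z_\Gamma(v)=2^{o(n)}Z_\Gamma(v).
\end{equation}
To see this, split the range $[-2K,2K]$ of each coefficient into four blocks of diameter at most $K$. If two of the $\gamma$ being counted have all their coefficients in the same blocks, then their difference is counted by $Z_\Gamma(v)$.

Let $\nu$ be the image under $\Sigma$ of the uniform measure on $\{\gamma\in\Gamma_0^\cR:|\Sigma(\gamma)|\le\frac14\}$, and let $F$ be its support. If $|I|=2^{-v}$ with $0\le v\le n$, then \eqref{Z} and \eqref{double} give
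\[
\nu(I)\le2^{o(n)}Z_{\Gamma_0}(v)/Z_{\Gamma_0}(2)=2^{-\alpha v+o(n)}.
\]
This is the first half of \eqref{goal}.

The set $F+\sum_{i\in J}t_iF$ is contained in $\Sigma(\Gamma_J^\cR)\cap[-d,d]$. Take a $3\delta$-separated subset of it, and choose a preimage $\gamma^p\in\Gamma_J^\cR$ of each point $p$ of this subset. The sets
\[
\gamma^p+\{\gamma\in\Gamma_J^\cR:|\Sigma(\gamma)|\le\delta\}
\]
are disjoint, each has $Z_{\Gamma_J}(n)$ elements, and they lie in the part of $(\Gamma_J+\Gamma_J)^\cR$ where $|\Sigma|\le d+1$. By \eqref{double} and \eqref{Z}, there are at most $2^{o(n)}Z_{\Gamma_J}(0)/Z_{\Gamma_J}(n)\le2^{\alpha'n+o(n)}$ points $p$. This is the second half of \eqref{goal}.
\end{proof}

\section{Upper bound for $N(\delta,\sigma,\e)$}\label{upper}

We first fix notation. Let $X=(U,W)$ be a random point of $[0,1)^k\times[0,1)^m$, and let $\w$ be uniform on $[0,1)^k$ and independent of $X$. Write $[x]_j=2^{-j}\lfloor2^jx\rfloor$, coordinate by coordinate. Given a matrix $T$, put
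\[
Y=U+TW,\qquad\cW_j=[W]_j,\qquad\cY_i=[Y+\w]_i.
\]
We write $\cW_j^b$ for the $b$th coordinate of $\cW_j$ and $\cW_j^{<b}$ for the earlier coordinates, and likewise for $\cY_i$. Note that $\cW_j=0$ for $j\le0$.

For discrete random variables $F$ and $G$, let $\iota(F\mid G)$ be the random variable obtained by evaluating $-\log\P(F=f\mid G=g,\w)$ at $f=F$, $g=G$. We write $\iota(F)$ when $G$ is trivial. This quantity is nonnegative, obeys the chain rule pointwise, and has mean $H(F\mid G,\w)$. If $F$ takes at most $2^u$ values once $G$ and $\w$ are given, then
\begin{equation}\label{tail}
\P\big(\iota(F\mid G)\ge u+v\big)\le2^{-v}\qquad(v\ge0).
\end{equation}

Let $q\ge1$ be an integer. For $3q\le s\le n$ and $0\le j\le n-s$, define
\[
I_{j,s}(T)=I\big(\cW_{j+3q}\,;\cY_{j+s+3q}\,\big|\,\cW_j,\cY_{j+s-3q},\w\big),\qquad B_s(T)=\frac1n\sum_{j=0}^{n-s}I_{j,s}(T).
\]
Thus $B_s(T)$ measures how much the digits of $Y$ reveal about the digits of $W$ roughly $s$ places earlier. For a given $T$, it can be large for only a few $s$.

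\begin{lemma}\label{budget}
If $n\ge3qd$, then for every $T$,
\[
\sum_{s=3q}^nB_s(T)\le\frac{18q^2}n\big(I(\cW_n;\cY_n\mid\w)+3qd\big)\le18dq^2.
\]
\end{lemma}

\begin{proof}
By the chain rule, $I_{j,s}(T)$ is the sum of the nonnegative numbers
\[
I(\cW_{u+1};\cY_{v+1}\mid\cW_u,\cY_v,\w)
\]
over $j\le u<j+3q$ and $j+s-3q\le v<j+s+3q$. Each pair $(u,v)$ occurs for at most $18q^2$ pairs $(j,s)$. The sum of these numbers over all $0\le u,v<n+3q$ is at most
\[
I(\cW_{n+3q};\cY_{n+3q}\mid\w)\le I(\cW_n;\cY_n\mid\w)+3qd\le mn+3qd.\qedhere
\]
\end{proof}

Call a nonempty set $S$ of integers in $[\sqrt n,n]$ \emph{$\beta$-uniform} if
\[
\Big|\frac1{|S|}\sum_{s\in S}e^{2\pi is\theta}-\frac1n\sum_{s=1}^ne^{2\pi is\theta}\Big|\le\beta\qquad\text{for all }\theta\in\R.
\]

\begin{lemma}\label{sampler}
For $0<\beta<1$ and large $n$, there is a $\beta$-uniform set with $\lceil100\beta^{-2}\log n\rceil$ elements.
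\end{lemma}

\begin{proof}
Draw this many elements independently and uniformly from $\{1,\dots,n\}$. With probability $1-o(1)$ they are distinct and at least $\sqrt n$. For fixed $\theta$, Hoeffding's inequality shows that the difference of the two averages exceeds $\beta/2$ with probability $O(n^{-3})$. This difference is $1$-periodic and $O(n)$-Lipschitz in $\theta$, so a union bound over the multiples of $n^{-2}$ in $[0,1]$ finishes the proof.
\end{proof}

The next proposition is the main estimate. Its hypothesis says that $Y$ leaves the early digits of $W$ undetermined, although the later digits of $Y$ are not uniformly distributed. We write $E_{ab}$ for the $k\times m$ matrix whose only nonzero entry is a $1$ in position $(a,b)$.

\begin{prop}\label{tech}
For $0<\eta<1$ there are $q\ge1$ and $\beta,c_0\in(0,1)$, depending only on $d$ and $\eta$, such that the following holds for all $n$ that are large in terms of $d$ and $\eta$. Let $S$ be $\beta$-uniform, let $X$ and $T$ be arbitrary, and let $0\le j_*<i_*\le n$ be integers. Suppose that with probability at least $\eta$,
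\begin{equation}\label{hyp}
\iota(\cW_{j_*}\mid\cY_{i_*})\ge\eta n\qquad\text{and}\qquad\iota(\cY_{i_*}\mid\cY_{j_*})\le k(i_*-j_*)-\eta n.
\end{equation}
Then
\begin{equation}\label{concl}
\frac1{|S|}\sum_{s\in S}\Big(B_s(T)+\sum_{a=1}^k\sum_{b=1}^mB_s(T+2^{-s}E_{ab})\Big)\ge c_0.
\end{equation}
\end{prop}

We postpone its proof and first complete the proof of Theorem \ref{main}.

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Put $\lambda=(1-\sigma/d)/4$ and $\eta=\sigma\lambda/(8d^2)$. Take $q,\beta,c_0$ from Proposition \ref{tech} and $S$ from Lemma \ref{sampler}. Let $\Theta$ consist of the planes $V_T$, for $T=0$ and for $T=2^{-s}E_{ab}$ with $s\in S$, together with their images under all permutations of the coordinates. Then $|\Theta|=O(\log n)$.

Suppose that $A$ is a $(\delta,\sigma,\e)$-set with $|\pi_VA|_\delta<\delta^{-k\sigma/d-\e}$ for all $V\in\Theta$, and let $X$ have the law $\mu$ in \eqref{frost}. We derive a contradiction when $\e$ is small in terms of $d$ and $\sigma$, and $n$ is large. The implicit constants below depend only on $d$.

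Let $h_l$ be the average of $H([X_J]_n)$ over all sets $J$ of $l$ coordinates. The increment $h_{l+1}-h_l$ is the average entropy of one coordinate given $l$ others, so $h_l$ is concave in $l$. In particular,
\[
h_k\ge\frac kd\,h_d\qquad\text{and}\qquad h_k\ge\frac{d-k}{d-1}\,h_1+\frac{k-1}{d-1}\,h_d.
\]
By \eqref{frost}, $h_d\ge\sigma n-O(\e n)$. By assumption, $H([X_J]_n)\le k\sigma n/d+O(\e n)$ whenever $|J|=k$. The first inequality now shows that $H([X_J]_n)=k\sigma n/d+O(\e n)$ for all such $J$. The second shows that $dh_1\le h_d+O(\e n)$, so that any two disjoint groups of coordinates of $[X]_n$ have mutual information $O(\e n)$.

Consequently, for any ordering of the coordinates and any of our matrices $T$,
\[
H(\cY_n\mid\cW_n,\w)\ge H([U]_n\mid\cW_n)-O(1)\ge k\sigma n/d-O(\e n).
\]
Since $H(\cY_n\mid\w)\le k\sigma n/d+O(\e n)$, we obtain
\begin{equation}\label{smallI}
I(\cW_n;\cY_n\mid\w)=O(\e n).
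\end{equation}
By Lemma \ref{budget}, the left side of \eqref{concl} for $T=0$ is $O(q^2\e)$.

It remains to verify \eqref{hyp} for $T=0$, $j_*=\lfloor\lambda n\rfloor$, and $i_*=n$. By \eqref{frost}, some coordinate of $[X]_{j_*}$ has entropy at least $\sigma j_*/d-O(\e n)$. Order the coordinates so that it belongs to $W$. For small $\e$, \eqref{smallI} gives
\[
\E\,\iota(\cW_{j_*}\mid\cY_n)\ge\sigma\lambda n/(2d)=4d\eta n.
\]
By \eqref{tail}, the same expectation is at most $\eta n+mn\,\P(\iota(\cW_{j_*}\mid\cY_n)\ge\eta n)+2$. So the first inequality in \eqref{hyp} has probability at least $2\eta$.

Given $\w$, the variable $\cY_n$ takes $O(2^{(k-4k\lambda+\e)n})$ values. If $\e<\lambda$, then \eqref{tail} shows that with probability $1-o(1)$,
\[
\iota(\cY_n\mid\cY_{j_*})\le\iota(\cY_n)\le(k-2k\lambda)n\le k(n-j_*)-\eta n.
\]
Proposition \ref{tech} therefore gives $c_0=O(q^2\e)$, which is false for small $\e$.
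\end{proof}

The proof of Proposition \ref{tech} rests on an estimate at a single pair of scales. Keep $T$ and $i_*$ fixed, put $\eta_1=\eta/(4d)$, and define
\[
\iota_{j,b}=\iota\big(\cW^b_{j+q}\,\big|\,\cW_j,\cW^{<b}_{j+q},\cY_{i_*}\big),\qquad\iota'_{i,a}=\iota\big(\cY_i^a\,\big|\,\cY_{i-q},\cY_i^{<a}\big).
\]
Consider the events
\[
\cA_j^b=\{\iota_{j,b}\ge\eta_1q\},\qquad\cD_i^a=\{\iota'_{i,a}\le(1-\eta_1)q\}.
\]
The first says that $W_b$ is still uncertain at scale $2^{-j}$. The second says that $Y_a$ is concentrated at scale $2^{-i}$.

\begin{lemma}\label{local}
Let $j\ge0$, $s\ge3q$, and $i=j+s\le i_*$. Put $T'=T+2^{-s}E_{ab}$. Then, for an absolute constant $C$,
\[
\P(\cA_j^b\cap\cD_i^a)\le C2^{-\eta_1q}+C2^{2q}\big(I_{j,s}(T)+I_{j,s}(T')\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Implicit constants in this proof are absolute. Let $\mathbf e$ be the $a$th basis vector of $\R^k$, and put
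\[
\tau=\big(I_{j,s}(T)+I_{j,s}(T')\big)^{1/2}+2^{-3q}.
\]
For $w\in\R^m$ let $\xi(w)=2^j(w_b-[w_b]_j)\in[0,1)$, and define
\[
Y'=Y+2^{-i}\xi(W)\mathbf e,\qquad\cY'_l=[Y'+\w]_l.
\]
Given $\cW_j$, the vectors $Y'$ and $U+T'W$ differ by a constant. Since $\w$ is uniform modulo $\Z^k$ and independent of $X$, the value of $I_{j,s}(T')$ is unchanged if we compute it with $Y'$. Thus, with
\[
Q=\cW_{j+3q},\qquad G=(\w,\cW_j,\cY_{i-3q}),\qquad G'=(\w,\cW_j,\cY'_{i-3q}),
\]
we have $I_{j,s}(T)=I(Q;\cY_{i+3q}\mid G)$ and $I_{j,s}(T')=I(Q;\cY'_{i+3q}\mid G')$. The uniformity of $\w$ also gives $\P(G\ne G')\le2^{-3q}$.

Let $\kappa(g)$ and $\kappa'(g)$ be the laws of $Q$ given $G=g$ and given $G'=g$, chosen arbitrarily where they are undefined. Let $\tilde Q$ be drawn from $\kappa(G)$, conditionally independently of $X$ given $G$.

\smallskip
\emph{An approximate symmetry.} Let $\phi(x,\tilde x,y)$ take values in $[0,1]$, and allow it to depend on $\w$. Suppose that, as a function of $y$, it oscillates by at most $2^{-3q}$ on each cube where $[y+\w]_{i+3q}$ is constant. We claim that
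\begin{equation}\label{swap}
\begin{aligned}
\E\,\phi(Q,\tilde Q,Y)&=\E\,\phi(\tilde Q,Q,Y)+O(\tau),\\
\E\,\phi(Q,\tilde Q,Y')&=\E\,\phi(\tilde Q,Q,Y')+O(\tau).
\end{aligned}
\end{equation}
By Pinsker's inequality, the law of $(G,\cY_{i+3q},Q,\tilde Q)$ is within $\tau$ in total variation of a law under which the last two entries are independent samples of $\kappa(G)$, given the first two. That law is symmetric in the last two entries, which gives the first line.

The same argument gives the second line if $\tilde Q$ is drawn from $\kappa'(G')$ instead. Now the laws of $(G,Q)$ and $(G',Q)$ are within $2^{-3q}$ in total variation, and so are those of $G$ and $G'$. Hence $\E\|\kappa(G')-\kappa'(G')\|_{\mathrm{TV}}\le2\cdot2^{-3q}$, and
\[
\E\|\kappa(G)-\kappa'(G')\|_{\mathrm{TV}}\le3\cdot2^{-3q}.
\]
So changing the law of $\tilde Q$ costs only $O(\tau)$, and \eqref{swap} follows.

\smallskip
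\emph{Approximate translation invariance.} The event $\cD_i^a$ has the form $\{Y\in\Omega\}$, where $\Omega=\Omega(\w)$ is a union of cubes of side $2^{-i}$ from the grid translated by $-\w$. On any line parallel to $\mathbf e$, each grid interval of length $2^{q-i}$ contains at most $2^{(1-\eta_1)q}$ grid intervals of length $2^{-i}$ that lie in $\Omega$. This is because each of them has conditional probability at least $2^{-(1-\eta_1)q}$. Define
\[
\chi(y)=\max\Big(0,\ 1-2^i\operatorname{dist}\big(y,\Omega\cap(y+\R\mathbf e)\big)\Big).
\]
This function majorizes $1_\Omega$ and is $2^i$-Lipschitz in the direction $\mathbf e$. It depends on the other coordinates only through their grid intervals of length $2^{-i}$. For integers $p\ge0$, put
\[
\psi_p(x,\tilde x,y)=1_{\{|\xi(\tilde x)-\xi(x)|\ge2^{-q}\}}\ \chi\big(y+p2^{-i}(\xi(\tilde x)-\xi(x))\mathbf e\big),
\]
and let $M_p=\E\,\psi_p(Q,\tilde Q,Y)$.

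Apply the second line of \eqref{swap} to $\phi(x,\tilde x,y)=\psi_p(x,\tilde x,y-2^{-i}\xi(x)\mathbf e)$. Since $|\xi(W)-\xi(Q)|\le2^{-3q}$, we have
\begin{align*}
\phi(Q,\tilde Q,Y')&=\psi_p(Q,\tilde Q,Y)+O(2^{-3q}),\\
\phi(\tilde Q,Q,Y')&=\psi_{p+1}(\tilde Q,Q,Y)+O(2^{-3q}).
\end{align*}
Applying the first line of \eqref{swap} to $\psi_{p+1}$, we conclude that $M_p=M_{p+1}+O(\tau)$. Therefore
\begin{equation}\label{avg}
M_0\le2^{-2q}\sum_{0\le p<2^{2q}}M_p+O(2^{2q}\tau).
\end{equation}

Let $\Delta=\xi(\tilde Q)-\xi(Q)$, and suppose that $|\Delta|\ge2^{-q}$. The points $Y+p2^{-i}\Delta\mathbf e$ with $0\le p<2^{2q}$ lie on a segment whose $2^{-i}$-neighborhood in its line meets at most $4\cdot2^q|\Delta|$ grid intervals of length $2^{q-i}$. Since $|\Delta|<1$, at most $4/|\Delta|$ of the points lie within $2^{-i}$ of any one interval of length $2^{-i}$. So $\chi$ is nonzero at no more than $16\cdot2^{(2-\eta_1)q}$ of them. By \eqref{avg},
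\begin{equation}\label{part1}
\P\big(\cD_i^a\cap\{|\Delta|\ge2^{-q}\}\big)\le M_0\le16\cdot2^{-\eta_1q}+O(2^{2q}\tau).
\end{equation}

\smallskip
\emph{The case of small $\Delta$.} We have $[\tilde Q]_j=[Q]_j$. So if $|\Delta|<2^{-q}$, then $\cW^b_{j+q}$ is one of three values determined by $\tilde Q$. Since $i\le i_*$, the variable $G$ is determined by $(\w,\cW_j,\cW^{<b}_{j+q},\cY_{i_*})$. Given these variables, $\tilde Q$ is therefore independent of $\cW^b_{j+q}$. On $\cA_j^b$, the value taken by $\cW^b_{j+q}$ has conditional probability at most $2^{-\eta_1q}$. Hence
\[
\P\big(\cA_j^b\cap\{|\Delta|<2^{-q}\}\big)\le3\cdot2^{-\eta_1q}.
\]
Adding this to \eqref{part1}, and using $2^{2q}2^{-3q}\le2^{-\eta_1q}$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tech}]
We take $\beta=\eta^3/(64d^2)$ and $q$ large in terms of $d$ and $\eta$. Define the random counts
\[
\mathbf A=\sum_{b=1}^m\ \sum_{0\le j<j_*}1_{\cA_j^b},\qquad\mathbf D=\sum_{a=1}^k\ \sum_{j_*+q\le i\le i_*}1_{\cD_i^a}.
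\]
We first show that both are often large.

Sum $\iota_{j,b}$ over all $b$ and all $-q<j<j_*$. By the chain rule, each residue class of $j$ modulo $q$ contributes at least $\iota(\cW_{j_*}\mid\cY_{i_*})$. So the sum is at least $\eta nq$ when \eqref{hyp} holds. It has at most $2mn$ terms, and each satisfies
\[
\iota_{j,b}\le\eta_1q+2q\,1_{\cA_j^b}+(\iota_{j,b}-2q)_+.
\]
Writing $R=\sum(\iota_{j,b}-2q)_+$, we find that \eqref{hyp} implies
\[
\tfrac12\eta nq\le2q(\mathbf A+mq)+R.
\]
By \eqref{tail}, $\E R\le4mn2^{-q}$. Thus $\P(R\ge\eta nq/8)\le\eta/2$ if $q$ is large. Outside this event, \eqref{hyp} gives $\mathbf A\ge\eta n/8$ for large $n$.

Next sum $\iota'_{i,a}$ over all $a$ and all $j_*+q\le i\le i_*$. Each residue class of $i$ contributes at most $\iota(\cY_{i_*}\mid\cY_{j_*})$. Each term is nonnegative, and exceeds $(1-\eta_1)q$ outside $\cD_i^a$. So \eqref{hyp} implies
\[
(1-\eta_1)\big(k(i_*-j_*-q)-\mathbf D\big)\le k(i_*-j_*)-\eta n,
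\]
and hence $\mathbf D\ge\eta n/2$ for large $n$. Altogether,
\begin{equation}\label{AD}
\E(\mathbf A\mathbf D)\ge\eta^3n^2/32.
\end{equation}

We now use the uniformity of $S$ to match the two kinds of scales. Fix $a$, $b$, and a point of the probability space. Let $f(j)=1_{\cA_j^b}$ for $0\le j<j_*$ and $g(i)=1_{\cD_i^a}$ for $j_*+q\le i\le i_*$, and extend both functions by zero to $\Z$. The function
\[
\Phi(s)=\sum_jf(j)g(j+s)=\int_0^1\overline{\hat f(\theta)}\,\hat g(\theta)\,e^{2\pi\sqrt{-1}\,s\theta}\,d\theta
\]
is supported in $\{1,\dots,n\}$. By Cauchy--Schwarz and Parseval,
\[
\frac1{|S|}\sum_{s\in S}\Phi(s)\ge\frac1n\sum_{s=1}^n\Phi(s)-\beta\|f\|_2\|g\|_2\ge\frac1n\sum_jf(j)\sum_ig(i)-\beta n.
\]
Summing over $a,b$, taking expectations, and using \eqref{AD}, we get
\[
\frac1{n|S|}\sum_{s\in S}\sum_{a,b}\ \sum_{0\le j\le i_*-s}\P(\cA_j^b\cap\cD^a_{j+s})\ge\frac{\eta^3}{64}.
\]
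For large $n$ every $s\in S$ is at least $3q$, so Lemma \ref{local} applies to each term. Let $\mathbf B$ be the left side of \eqref{concl}. The lemma and Cauchy--Schwarz give
\[
\eta^3/64\le Cd^2\big(2^{-\eta_1q}+2^{2q}\mathbf B^{1/2}\big).
\]
Choose $q$ so large that also $Cd^22^{-\eta_1q}\le\eta^3/128$. Then $\mathbf B$ is bounded below by a positive constant depending only on $d$ and $\eta$.
\end{proof}

\section{A Marstrand--Mattila theorem with few directions}\label{mm}

In \S\ref{upper}, the quantities $B_s$ were small because the coordinates of $X$ were nearly independent. For Theorem \ref{marstrand} this is not available. We instead use slopes with many nonzero digits. By Lemma \ref{budget}, $B_s(T)$ is then small for most of the positions $s$ of those digits, while Proposition \ref{tech} shows that this cannot happen near a direction with a small projection.

\begin{proof}[Proof of Theorem \ref{marstrand}]
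Replacing $\sigma$ by $\min(\sigma,k)$ preserves \eqref{frost}, so assume $\sigma\le k$. Let $X$ have law $\mu$. Put $\eta=\e^2/(20d)$, take $q,\beta,c_0$ from Proposition \ref{tech}, and take $S$ from Lemma \ref{sampler}. Let $L_0$ be a large integer, to be chosen in terms of $d$ and $\e$. Let $\mathcal T$ be the set of $k\times m$ matrices in which each entry is a sum of exactly $L_0$ distinct numbers $2^{-s}$ with $s\in S$. These entries lie in $[0,1]$. Put $\Theta=\{V_T:T\in\mathcal T\}$. For large $n$,
\[
|\Theta|=|\mathcal T|\le|S|^{kmL_0}\le(\log n)^{2kmL_0}.
\]

Call $T\in\mathcal T$ \emph{bad} if the event
\begin{equation}\label{bad}
\iota(\cY_n)\le(\sigma-(k+3)\e)n
\end{equation}
has probability at least $\e/2$. Suppose that $T$ is not bad and $\mu(A)\ge\e$. Then with probability at least $\e/2$ we have $X\in A$ while \eqref{bad} fails. So for some value of $\w$, the image of $A$ meets at least $\frac\e22^{(\sigma-(k+3)\e)n}$ cubes of the translated grid of side $\delta$. For large $n$ this gives the required bound for $|\pi_{V_T}A|_\delta$. It remains to show that at most $\e|\mathcal T|$ matrices are bad.

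\smallskip
\emph{Bad matrices satisfy \eqref{concl}.} Let $T$ be bad, and put $\ell=\lfloor\e n/(4d)\rfloor$. On the event \eqref{bad}, the largest multiple $i\le n$ of $\ell$ satisfies
\begin{equation}\label{stop}
\iota(\cY_i)\le(\sigma-\e)i-2\e n.
\end{equation}
Let $i_*$ be the least nonnegative multiple of $\ell$ satisfying \eqref{stop}. Then $i_*>0$, and we put $j_*=i_*-\ell$. By minimality,
\[
\iota(\cY_{i_*}\mid\cY_{j_*})=\iota(\cY_{i_*})-\iota(\cY_{j_*})\le(\sigma-\e)\ell\le k\ell-\eta n.
\]

For each $i\le n$, the values of $\w$, $\cW_i$, and $\cY_i$ confine $X$ to a ball of radius $O(2^{-i})$. So \eqref{frost} gives $\iota(\cW_i,\cY_i)\ge\sigma i-\e n-O(1)$. Subtracting \eqref{stop}, we obtain
\[
\iota(\cW_{i_*}\mid\cY_{i_*})\ge\e n-O(1).
\]
By \eqref{tail}, outside an event of probability $o(1)$ we have
\[
\iota(\cW_i\mid\cW_{i-\ell},\cY_i)\le2d\ell\le\e n/2
\]
for every positive multiple $i\le n$ of $\ell$. Then $\iota(\cW_{j_*}\mid\cY_{i_*})\ge\e n/2-O(1)\ge\eta n$.

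The index $i_*$ takes at most $5d/\e$ values. Hence for one fixed pair $(j_*,i_*)$, the inequalities \eqref{hyp} hold with probability at least $(\e/2-o(1))\e/(5d)\ge\eta$. By Proposition \ref{tech}, $T$ satisfies \eqref{concl}.

\smallskip
\emph{Few matrices satisfy \eqref{concl}.} Choose $T\in\mathcal T$ and $s\in S$ uniformly and independently. By Lemma \ref{budget}, the average of $B_s(T)$ is at most $18dq^2/|S|$.

Fix $a,b$, and let $T'=T+2^{-s}E_{ab}$. With probability $L_0/|S|$, the position $s$ already carries a nonzero digit of $T_{ab}$, and in that case we use $B_s(T')\le18dq^2$. Otherwise $T'_{ab}$ has exactly $L_0+1$ nonzero binary digits. Conditionally on this case and on $T'$, the number $s$ is uniformly distributed among their positions. By Lemma \ref{budget} applied to $T'$, the conditional average of $B_s(T')$ is at most $18dq^2/(L_0+1)$.

The average over $T\in\mathcal T$ of the left side of \eqref{concl} is therefore at most
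\[
18d^3q^2\Big(\frac1{L_0+1}+\frac{L_0}{|S|}\Big).
\]
Since $|S|\ge\log n$, this is at most $c_0\e$ if we first choose $L_0$ large and then take $n$ large. By Markov's inequality, at most $\e|\mathcal T|$ matrices satisfy \eqref{concl}. The theorem follows with $L=2kmL_0$.
\end{proof}

\end{document}
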